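\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\nh}{\nabla_{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Optimal domains and free boundaries for fractional sub-Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
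We study the domains of given volume in a Carnot group that minimize the first Dirichlet eigenvalue of the fractional sub-Laplacian. These are the domains whose heat content decays most slowly. For every Carnot group and every order $\alpha\in(0,2)$ we prove that they exist, are bounded, and have finite horizontal perimeter. Their boundary is an intrinsic $C^1$ hypersurface with H\"older continuous normal, outside a closed set of dimension at most $Q-2$, where $Q$ is the homogeneous dimension. We obtain this from a regularity theory for the fractional one-phase free boundary problem on Carnot groups. The proofs use no monotonicity formula and no deformation of the domain.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\G$ be a Carnot group with sub-Laplacian $\Delta_{\mathcal H}\ge0$, and let $0<\alpha<2$. The fractional heat content of an open set $\Omega$ is
\[
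\widetilde H^{(\alpha)}_\Omega(t)=\int_\Omega\mathbb P_x(\tau_\Omega>t)\,dx ,
\]
where $\tau_\Omega$ is the exit time of the process generated by $-\Delta_{\mathcal H}^{\alpha/2}$. Gordina, Luo, Pinamonti and Sarkar \cite{GLPS} showed that for bounded connected $\Omega$ it decays like $e^{-t\lambda_1(\Omega)}$, where $\lambda_1(\Omega)$ is the first Dirichlet eigenvalue of $\Delta_{\mathcal H}^{\alpha/2}$. They also found its small-time behavior when the boundary satisfies suitable conditions. This raises the Faber--Krahn question: which domains of a given volume retain heat longest, and how regular are they?

In $\mathbb R^n$ symmetrization shows that the answer is a ball. On a non-abelian Carnot group this tool is not available, and one has to treat $\partial\Omega$ as a free boundary. The relevant problem is the fractional version of the one-phase problem of Alt and Caffarelli \cite{AC}, introduced by Caffarelli, Roquejoffre and Sire \cite{CRS}.

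The Euclidean theory is well developed. Flat free boundaries are regular by \cite{DR,DSS}. Finiteness of the perimeter and bounds on the singular set were proved in \cite{DS,EKPSS} with the help of a monotonicity formula, and Tortone \cite{T} applied this theory to fractional eigenvalues. For general stable kernels on $\mathbb R^n$, where no monotonicity formula is known, Ros-Oton and Weidner \cite{RW1,RW2} proved optimal regularity of minimizers and an improvement of flatness theorem.

Much less is known on Carnot groups. For the local one-phase problem in step two, Ferrari, Forcillo and Merlino \cite{FFM} proved Lipschitz continuity of almost minimizers. The natural Alt--Caffarelli--Friedman functional is not monotone in the Heisenberg group \cite{FF}. Inner variations are also unavailable, because many Carnot groups have no compactly supported contact vector fields. We know of no earlier result on the free boundary of the fractional problem in a non-abelian group. Our results hold in every Carnot group and for every $\alpha\in(0,2)$.

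\begin{enumerate}[leftmargin=*]
\item \textbf{Optimal domains.} Theorem~\ref{thm:FK} shows that Faber--Krahn domains exist, are bounded, have finite horizontal perimeter and satisfy the volume density condition of \cite{GLPS}. Their boundary is regular outside a closed set of dimension at most $Q-2$.
\item \textbf{Flat free boundaries.} Theorem~\ref{thm:flat} shows that the free boundary of a minimizer close to a vertical half-space solution is an intrinsic regular hypersurface with H\"older continuous normal.
\item \textbf{The singular set.} Theorem~\ref{thm:sing} shows that the free boundary of every minimizer has locally finite perimeter, and that its singular set has Minkowski dimension at most $Q-2$.
\end{enumerate}

Let us describe the two main steps. For flat solutions we follow the compactness scheme of De Silva \cite{D}, but we do not prove a Harnack inequality. Instead we regard the long jumps of the operator as a smooth source term. What remains is an operator of finite range with a positive zeroth order term, and it satisfies a comparison principle on the whole half-space. This gives both the convergence of flat solutions and the regularity of their limit. The argument does not need the limiting hyperplane to be a Carnot group, and in general it is not one.

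For the singular set we compare a minimizer with its translate in a central direction. The nonlocal interaction between the regions where one exceeds the other shows that the minimizer is almost monotone in that direction in most small balls. This use of the interaction term comes from Cinti, Serra and Valdinoci \cite{CSV}, who localize by deforming the domain. We localize with a cutoff whose width is the distance to the free boundary. Monotonicity in a direction of degree at least two forces invariance at small scales, an idea of Ambrosio, Kleiner and Le Donne \cite{AKL}. We can then pass to a quotient and repeat. The counting of balls is in the spirit of quantitative stratification \cite{CN}.

Section~\ref{s:prelim} fixes notation and Section~\ref{s:main} states the results. Sections~\ref{s:basic} and~\ref{s:linear} treat the basic properties of minimizers and the linearized problem. The three theorems are proved in Sections~\ref{s:flat}, \ref{s:sing} and~\ref{s:FK}.

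\section{Preliminaries}\label{s:prelim}

\subsection{Carnot groups}
Let $\G$ be a Carnot group of dimension at least two, with Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_k$, identity $e$, dilations $\delta_r$ and homogeneous dimension $Q$. We use exponential coordinates, and $\pi:\G\to V_1$ is the projection, which is a homomorphism. We write $d$ for the Carnot--Carath\'eodory distance, $\|x\|=d(e,x)$, $\B(x,r)$ for open balls, $\B_r=\B(e,r)$, and $|A|$ for Haar measure. All dimensions refer to $d$. Integration along geodesics gives, for smooth $\chi$,
\begin{equation}\label{eq:taylor}
|\chi(xg)-\chi(x)-\langle\nh\chi(x),\pi g\rangle|\le C\|g\|^2\sup_{\B(x,\|g\|)}|\nh^2\chi| .
\end{equation}

For a unit vector $\nu\in V_1$ put $x_\nu=\langle\pi x,\nu\rangle$. Then $\W=\{x_\nu=0\}$ is a normal subgroup of homogeneous dimension $Q-1$. We write $x=w\exp(t\nu)=(w,t)$ with $w\in\W$ and $t=x_\nu$. In these coordinates $dx=dw\,dt$, $|t|\le\|x\|$, $\|w\|\le2\|x\|$, the left-invariant field $\nu$ is $\partial_t$, and
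\[
(w,t)(h,\tau)=(w\,c_t(h),t+\tau),\qquad c_t(h)=\exp(t\nu)\,h\exp(-t\nu).
\]

Throughout the paper
\[
s=\frac\alpha2,\qquad \gamma=\frac12\min\{s,1-s\},\qquad \omega(x)=(1+\|x\|)^{1+\gamma},\qquad U_\nu=(x_\nu)_+^s .
\]
Unless we say otherwise, constants depend only on $\G$ and $s$.

\subsection{The fractional sub-Laplacian}
Let $p(\tau,\cdot)$ be the heat kernel. The operator $L=\Delta_{\mathcal H}^{s}$ is given by
\[
Lf(x)=\mathrm{p.v.}\!\int (f(x)-f(xg))K(g)\,dg,\qquad K=\frac{s}{\Gamma(1-s)}\int_0^\infty p(\tau,\cdot)\frac{d\tau}{\tau^{1+s}},
\]
see \cite{FeFr,GLPS}. The kernel $K$ is smooth and positive off $e$, homogeneous of degree $-Q-2s$, and $K(g^{-1})=K(g)$. Since $\pi$ maps hypoelliptic Brownian motion to Euclidean Brownian motion,
\begin{equation}\label{eq:marginal}
\pi_*(K\,dg)\text{ is the kernel of }(-\Delta)^s\text{ on }V_1 .
\end{equation}
In particular $L$ acts on functions of $x_\nu$ as $(-\partial_t^2)^s$. Put
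\[
\E(f,g)=\frac12\iint(f(x)-f(y))(g(x)-g(y))K(x^{-1}y)\,dx\,dy,\qquad
\|f\|_*=\int\frac{|f(x)|\,dx}{(1+\|x\|)^{Q+2s}},
\]
$\E(f)=\E(f,f)$, and $H^s=\{f\in L^2:\E(f)<\infty\}$. Equations are meant in the sense of distributions.

Left convolution commutes with $L$. Mollifying therefore gives the usual \emph{touching principle}. Suppose that $f$ is continuous and $Lf\ge m$ near $x_0$, that $v\le f$ on $\G$, and that $v$ is smooth near $x_0$ with $v(x_0)=f(x_0)$. If $\|f\|_*+\|v\|_*<\infty$, then $Lv(x_0)\ge m$.

We use three classical facts in one dimension.
\begin{enumerate}[leftmargin=*,label=(O\arabic*)]
\item For $t>0$ we have $(-\partial_t^2)^st_+^a=-c_at^{a-2s}$, where $c_{s-1}=c_s=0$ and $c_a>0$ for $s<a<2s$.
\item A nonnegative $s$-harmonic function on $(0,\infty)$ that vanishes elsewhere is a combination of $t^{s-1}$ and $t^s$. On $(0,1)$ the same holds with $t^{s-1}(1-t)^s$ and $t^s(1-t)^{s-1}$. See \cite{B,BB}.
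\item Suppose $f$ vanishes off $(0,3)$, $|f|\le t^{s-1}$, and $|(-\partial_t^2)^sf|\le1$ on $(0,1)$. Then $|f-at^{s-1}-bt^s|\le Ct^{s+\gamma}$ on $(0,\frac12]$, for some $a,b$ with $|a|+|b|\le C$.
\end{enumerate}
For (O3), subtract the bounded solution of the Dirichlet problem on $(0,1)$ with the same data. Its quotient by $t^s$ is in $C^\gamma[0,\frac12]$ by \cite[Theorem~1.2]{RS} and the explicit Poisson kernel. By (O2) the difference is a multiple of $t^{s-1}(1-t)^s$.

The following mean value formula is adapted from Silvestre \cite{S}.

\begin{lemma}\label{lem:mean}
There are a smooth probability density $\mu$, comparable to $(1+\|x\|)^{-Q-2s}$, and $\kappa\in C_c^\infty(\B_1)$ such that the averages $f^{[r]}(x)=\int f(x\delta_rg)\mu(g)\,dg$ satisfy $|\nh f^{[r]}|\le Cr^{-1}|f|^{[r]}$ and
\begin{equation}\label{eq:mean}
f^{[r/2]}(x)-f^{[r]}(x)=r^{2s-Q}\big\langle Lf,\kappa(\delta_{1/r}(x^{-1}\,\cdot\,))\big\rangle .
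\end{equation}
\end{lemma}
\begin{proof}
The Riesz kernel $G=c\int_0^\infty\tau^{s-1}p(\tau,\cdot)\,d\tau$ is positive, homogeneous of degree $2s-Q$, and $LG=0$ off $e$. Choose $c$ so that $\{G\ge1\}\subset\B_1$. Let $\Psi$ be smooth and concave, with $\Psi(a)=a$ for $a\le1$ and $\Psi$ constant for $a\ge2$. Put $G_1=\Psi(G)$. Concavity gives $LG_1>0$. For large $x$ we have $LG_1(x)=\int(G-G_1)(y)K(x^{-1}y)\,dy$, which gives the decay of $LG_1$ and of its invariant derivatives. Take $\mu=LG_1$ and $\kappa=2^{Q-2s}G_1\circ\delta_2-G_1$, both divided by $\int LG_1$.
\end{proof}

Summing \eqref{eq:mean} over dyadic scales has two consequences. If $|Lf|\le m$ in $\B_2$, then
\begin{equation}\label{eq:interior}
\|f\|_{C^s(\B_1)}\le C(m+\|f\|_*).
\end{equation}
If $f\ge0$ and $Lf=0$ in $\B(x,2r)$, then $f=f^{[r]}$ near $x$. In that case $|\nh f(x)|\le Cf(x)/r$, and $f(x)>0$ unless $f\equiv0$.

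\section{Main results}\label{s:main}

\subsection{Optimal domains}
For an open set $\Omega$ let $\lambda_1(\Omega)$ be the infimum of $\E(u)$ over $u\in C_c^\infty(\Omega)$ with $\|u\|_2=1$. We call $\Omega$ an \emph{intrinsic regular domain} near $p\in\partial\Omega$ if, near $p$, $\Omega=\{\Phi>0\}$ for a continuous function $\Phi$ whose horizontal gradient is continuous and does not vanish. The inner normal is then $\nh\Phi/|\nh\Phi|$.

\begin{theorem}\label{thm:FK}
Let $\G$ be a Carnot group and $0<\alpha<2$. Among open sets of volume one, $\lambda_1$ attains a minimum $\lambda_*>0$. Every minimizing set coincides, up to a null set, with a minimizing open set $\Omega$ that has the following properties.
\begin{enumerate}[leftmargin=*]
\item $\Omega$ is bounded and has finite horizontal perimeter. Moreover $|\B(p,r)\setminus\overline\Omega|\ge cr^Q$ for all $p\in\partial\Omega$ and $r>0$.
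\item There is a closed set $\Sigma\subset\partial\Omega$ of upper Minkowski dimension at most $Q-2$ such that $\Omega$ is an intrinsic regular domain near every $p\in\partial\Omega\setminus\Sigma$. The inner normal $\nu(p)$ is locally H\"older continuous on $\partial\Omega\setminus\Sigma$.
\item $\Omega=\{u>0\}$ for a first eigenfunction $u\in C^{\alpha/2}(\G)$ with $\|u\|_2=1$. At every $p\in\partial\Omega\setminus\Sigma$,
\[
u(pg)=\frac{\sqrt{\alpha\lambda_*/Q}}{\Gamma(1+\alpha/2)}\,\langle\nu(p),\pi g\rangle_+^{\alpha/2}+o(\|g\|^{\alpha/2}).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By the spectral theorem, $-t^{-1}\log\widetilde H^{(\alpha)}_{\Omega'}(t)\to\lambda_1(\Omega')$ as $t\to\infty$ for every open set $\Omega'$ of finite volume. So these domains have the slowest exponential rate of cooling. By (1) they also satisfy the hypotheses of \cite[Proposition~6.1 and Theorem~3.11]{GLPS}. Hence for $\alpha<1$ the quotient $(1-\widetilde H^{(\alpha)}_\Omega(t))/t$ tends, as $t\to0$, to the fractional horizontal perimeter of $\Omega$, which is finite.
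\end{remark}

\subsection{The one-phase problem}
Put $\Lambda=\Gamma(1+s)^2$. Any other positive value is reached by multiplying $u$ by a constant.

\begin{definition}
Let $O\subset\G$ be open and $M\ge0$. A function $u\ge0$ on $\G$ with $u\in H^s_{\rm loc}(O)$ and $\|u\|_*<\infty$ is an \emph{$M$-minimizer in $O$} if
\begin{equation}\label{eq:min}
2\E(u,\varphi)+\E(\varphi)+\Lambda\int\big(\one_{\{u+\varphi>0\}}-\one_{\{u>0\}}\big)\ge-M\|\varphi\|_1
\end{equation}
for all $\varphi\in H^s$ with compact support in $O$. It is an \emph{entire minimizer} if $O=\G$ and $M=0$.
\end{definition}

For $M=0$ these are the local minimizers of $\E(u)+\Lambda|\{u>0\}|$. We shall see that $u$ is continuous in $O$. Its \emph{free boundary} is $\F(u)=O\cap\partial\{u>0\}$. The rescaled function
\[
u_{p,r}(x)=r^{-s}u(p\,\delta_rx)
\]
is an $r^sM$-minimizer in the rescaled domain.

\begin{theorem}\label{thm:flat}
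There are $\eps_0,r_0\in(0,1)$ and $C$ with the following property. Let $u$ be an $\eps_0$-minimizer in $\B_2$ with $e\in\F(u)$. Suppose that for a unit vector $\nu\in V_1$,
\begin{equation}\label{eq:flat0}
(x_\nu-\eps_0)_+^s\le u\le(x_\nu+\eps_0)_+^s\quad\text{in }\B_1 .
\end{equation}
Then for each $p\in\F(u)\cap\B_{r_0}$ there is a unit vector $\nu(p)\in V_1$ with
\begin{equation}\label{eq:expansion}
\big(g_{\nu(p)}-C\|g\|^{1+\gamma/2}\big)_+^s\le u(pg)\le\big(g_{\nu(p)}+C\|g\|^{1+\gamma/2}\big)_+^s\quad\text{for }\|g\|\le4r_0 .
\end{equation}
The set $\{u>0\}$ is an intrinsic regular domain near $p$, with inner normal $\nu(p)$. For $p,q\in\F(u)\cap\B_{r_0}$,
\begin{equation}\label{eq:cone}
|\nu(p)-\nu(q)|\le Cd(p,q)^{\gamma/2},\qquad |(p^{-1}q)_\nu|\le d(p,q)/10 .
\end{equation}
\end{theorem}

We say that an $M$-minimizer in $O$ is \emph{flat at $(p,r)$} if $p\in\F(u)$, $\B(p,2r)\subset O$, $r^sM\le\eps_0$, and $u_{p,r}$ satisfies \eqref{eq:flat0} on a neighborhood of $\overline\B_1$, for some $\nu$ and with a number smaller than $\eps_0$ in place of $\eps_0$. The \emph{singular set} consists of the points $p\in\F(u)$ such that $u$ is not flat at any $(p,r)$. By \eqref{eq:expansion} it is closed in $O$.

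\begin{theorem}\label{thm:sing}
Let $u$ be an $M$-minimizer in $O$. Then $\{u>0\}$ has locally finite horizontal perimeter in $O$. Every compact subset of the singular set has upper Minkowski dimension, and hence Hausdorff dimension, at most $Q-2$.
\end{theorem}

\begin{remark}
Finite perimeter alone gives rectifiability of the reduced boundary, by a recent theorem of Verzellesi \cite{V}, but it gives no open regular part. We do not know whether the bound $Q-2$ is sharp. In $\mathbb R^n$ the monotonicity formula yields $n-3$ \cite{EKPSS}. We do not address higher regularity or the exact shape of the optimal domains.
\end{remark}

\section{Basic properties of minimizers}\label{s:basic}

\begin{lemma}\label{lem:growth}
Let $u$ be a $1$-minimizer in $\B_2$. Then $\|u\|_{C^s(\B_1)}\le C(1+\|u\|_*)$. If $u(e)=0$, then $\|u\|_*\le C$.
\end{lemma}
\begin{proof}
Let $x\in\B_1$, $r\le1$ and $\chi\in C_c^\infty(\B_1)$. Put $\varphi=\chi(\delta_{1/r}(x^{-1}\,\cdot\,))$. Testing \eqref{eq:min} with $\pm r^s\varphi$ gives $|\langle Lu,\varphi\rangle|\le C_\chi r^{Q-s}$. Apply this to $\kappa$ and to its right-invariant derivatives. By \eqref{eq:mean}, $u^{[r/2]}-u^{[r]}$ is $O(r^s)$ on $\B_1$, and its horizontal gradient is $O(r^{s-1})$. Summing over dyadic $r$ shows that $\|u-u^{[1]}\|_{C^s(\B_1)}\le C$. Both claims follow, since $u^{[1]}(e)\ge c\|u\|_*$.
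\end{proof}

Small multiples of test functions in \eqref{eq:min} show that an $M$-minimizer satisfies
\begin{equation}\label{eq:EL}
Lu\le M\ \text{ in }O,\qquad |Lu|\le M\ \text{ in }O\cap\{u>0\}.
\end{equation}
For an entire minimizer with nonempty free boundary, scaling gives
\begin{equation}\label{eq:entire}
[u]_{C^s(\G)}\le C,\qquad |\nh u|\le C\dist(\cdot,\F(u))^{s-1}\ \text{ off }\F(u).
\end{equation}

We need a cutoff estimate. Let $r\le R$ and $0<\eta\le1$. Take a smooth $0\le\zeta\le1$ that equals $1$ on $\B_r$, is supported in $\B_{r+\eta/2}$, and has horizontal derivatives of order one and two bounded by $C\eta^{-2}$. Then
\begin{equation}\label{eq:cutoff}
\E(\zeta f)-2\E(f,\zeta f)\le C_R\,\eta^{-Q-2}\int_{\B_{r+\eta}}\big(f^2+\|f\|_*|f|\big).
\end{equation}
Indeed, put $\xi=1-\zeta$ and use subscripts for values. The left side is the integral of $(\xi_xf_x-\xi_yf_y)^2-(f_x-f_y)^2$ against $K/2$. For $x,y\in\B_{r+\eta}$ this expression is at most $(\xi_x-\xi_y)(\xi_xf_x^2-\xi_yf_y^2)$, and we use symmetry and the bound on $L\zeta$. For $y\notin\B_{r+\eta}$ it is at most $2\zeta_x|f_x||f_y|$.

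\begin{lemma}\label{lem:nondeg}
For each $N$ there is $\eps>0$ such that a $1$-minimizer in $\B_2$ with $\|u\|_*\le N$ and $u\le\eps$ in $\B_1$ vanishes in $\B_{1/2}$.
\end{lemma}
\begin{proof}
Put $m(r)=|\B_r\cap\{u>0\}|$ and $a(r)=\sup_{\B_r}u$. Testing with $-\zeta u$ and using \eqref{eq:cutoff} gives
\[
m(r)\le C\eta^{-Q-2}a(r+\eta)\,m(r+\eta).
\]
H\"older continuity gives $a(r)\le C\eta^{-s}m(r+\eta)^{s/Q}$. Hence $m(3/4)\le C\eps$, and $m(r)\le C\eta^{-Q-3}m(r+2\eta)^{1+s/Q}$ for $r+2\eta\le1$. For small $\eps$, De Giorgi's iteration yields $m(1/2)=0$.
\end{proof}

By Lemmas~\ref{lem:growth} and~\ref{lem:nondeg}, for $p\in\F(u)$ and small $r$ the set $\B(p,r)\cap\{u>0\}$ contains a ball of radius $cr$. In particular $|\F(u)|=0$.

\begin{lemma}\label{lem:compact}
Let $u_j$ be $M_j$-minimizers in $\B_{R_j}$ with $e\in\F(u_j)$, where $M_j\to0$ and $R_j\to\infty$. A subsequence converges locally uniformly and in $\|\cdot\|_*$ to an entire minimizer $u$. If $u=0$ on an open set, then on each of its compact subsets $u_j=0$ for large $j$. Limits of points of $\F(u_j)$ belong to $\F(u)$, and $\one_{\{u_j>0\}}\to\one_{\{u>0\}}$ in $L^1_{\rm loc}$.
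\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:growth} to $(u_j)_{e,r}$. For fixed $r$ and large $j$ it gives a H\"older bound on $\B_r$, and it shows that $\G\setminus\B_r$ contributes at most $Cr^{-s}$ to $\|u_j\|_*$. So a subsequence converges as claimed. By \eqref{eq:EL} and the identity
\[
\E(\zeta u_j)=\E(u_j,\zeta^2u_j)+\frac12\iint u_j(x)u_j(y)(\zeta_x-\zeta_y)^2K,
\]
it also converges weakly in $H^s_{\rm loc}$.

Given $\varphi$, choose $\zeta=1$ on its support and put $f_j=u_j-u$. Test $u_j$ with $\varphi-\zeta f_j$. By weak convergence, the energy terms in \eqref{eq:min} equal
\[
2\E(u,\varphi)+\E(\varphi)+\big[\E(\zeta f_j)-2\E(f_j,\zeta f_j)\big]+o(1).
\]
The bracket is at most $o(1)$ by \eqref{eq:cutoff}. By Fatou's lemma, the upper limit of the measure term is at most the one for $(u,\varphi)$ plus $\Lambda|\{0<\zeta<1\}|$. The last quantity can be made arbitrarily small, so $u$ is an entire minimizer. The remaining claims follow from Lemma~\ref{lem:nondeg} and $|\F(u)|=0$.
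\end{proof}

\begin{corollary}\label{cor:cork}
There is $c>0$ such that, if $u$ is a $c$-minimizer in $\B_{1/c}$ with $e\in\F(u)$, then $\B_1\cap\{u=0\}$ contains a ball of radius $c$. Consequently the positivity set of an entire minimizer is the interior of its closure.
\end{corollary}
\begin{proof}
Otherwise Lemma~\ref{lem:compact} gives an entire minimizer with $e\in\F(u)$ whose zero set has no interior in $\B_1$, and so is null there. Then \eqref{eq:min} gives $Lu=0$ in $\B_1$. This contradicts $u(e)=0$ and $u\not\equiv0$.
\end{proof}

\begin{lemma}\label{lem:slope}
If $A>0$ and $AU_\nu$ is an entire minimizer, then $A=1$.
\end{lemma}
\begin{proof}
Let $f\in H^s(\mathbb R)$ be bounded with compact support, and let $\zeta\in C_c^\infty(\W)$ take values in $[0,1]$. Put $\zeta_R=\zeta\circ\delta_{1/R}$ and test with $\varphi=f(t)\zeta_R(w)$. If $\E_1$ is the one-dimensional form, then $\E(U_\nu,\varphi)=\E_1(t_+^s,f)\int\zeta_R$. For $x=(w,t)$ and $g=(h,\tau)$ write
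\[
\varphi(x)-\varphi(xg)=\zeta_R(w)\big(f(t)-f(t+\tau)\big)+f(t+\tau)\big(\zeta_R(w)-\zeta_R(wc_t(h))\big).
\]
The first term has energy $\E_1(f)\int\zeta_R^2$. When $t+\tau\in\operatorname{supp}f$, the quantity $R^{1-Q}\|\zeta_R-\zeta_R(\cdot\,c_t(h))\|_2^2$ is at most $C\min\{1,\|g\|^2\}$, and it tends to zero as $R\to\infty$. So the second term has energy $o(R^{Q-1})$.

Divide \eqref{eq:min} by $R^{Q-1}$, let $R\to\infty$, and let $\zeta$ tend to the indicator of a ball. We find that $At_+^s$ minimizes $\E_1+\Lambda|\{\cdot>0\}|$ on $\mathbb R$ under such perturbations $f$. The Euclidean first variation formula \cite{CRS,FR} states that then $\Gamma(1+s)^2A^2=\Lambda$.
\end{proof}

\begin{lemma}\label{lem:FBC}
Let $u$ be an $M$-minimizer and $p\in\F(u)$. Let $\Phi$ be smooth, with $\Phi(p)=0$ and $\nh\Phi(p)\neq0$. If $u\ge\Phi_+^s$ near $p$, then $|\nh\Phi(p)|\le1$. If $u\le\Phi_+^s$ near $p$, then $|\nh\Phi(p)|\ge1$.
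\end{lemma}
\begin{proof}
Let $\nu$ be the direction of $\nh\Phi(p)$ and $H=\{x_\nu>0\}$. We first prove a Hopf lemma: if $f\ge0$ is continuous, $f\not\equiv0$, $\|f\|_*<\infty$ and $Lf\ge0$ in $H$, then $f\ge cU_\nu$ near $e$ for some $c>0$.

The touching principle gives $f>0$ in $H$. Take a cutoff $\zeta\in C_c^\infty(\B_1)$ equal to $1$ near $e$, and a bump function $\eta\ge0$ supported in $H\setminus\overline\B_2$. For large $N$, the function $v=U_\nu\one_{\B_2}-2(1-\zeta)+N\eta$ satisfies $Lv<0$ in $H\cap\B_1$, and $v\le N\eta$ elsewhere. For small $c$ we have $cv\le f$ off $H\cap\B_1$. The touching principle extends this inequality to $\G$, which proves the claim.

Suppose $u\ge\Phi_+^s$ near $p$. Let $A$ be the largest number such that some entire minimizer $v$ with $e\in\F(v)$ satisfies $v\ge AU_\nu$. It exists by Lemmas~\ref{lem:growth} and~\ref{lem:compact}, and a blow-up of $u$ shows that $A\ge|\nh\Phi(p)|^s$. If $v\ne AU_\nu$, the Hopf lemma gives $v\ge(A+c)U_\nu$ near $e$. A blow-up of $v$ then contradicts the choice of $A$. So $v=AU_\nu$, and $A=1$ by Lemma~\ref{lem:slope}.

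For the second claim take the smallest $A$ with $v\le AU_\nu$. It is positive because $v\not\equiv0$. Apply the Hopf lemma to $AU_\nu-v$, which is a supersolution in $H$ by \eqref{eq:EL}.
\end{proof}

\section{The linearized problem}\label{s:linear}

Fix $\nu$ and let $H=\{t>0\}$. The constants in this section are uniform in $\nu$, because the unit sphere of $V_1$ is compact.

\begin{proposition}\label{prop:linear}
Let $\psi_*\le\psi^*$ be lower and upper semicontinuous functions on $\overline H$, bounded in absolute value by $\omega$, and equal to $\psi$ in $H$. Assume that $L(t_+^{s-1}\psi)=0$ in $H$ and that
\begin{enumerate}[leftmargin=*,label=\rm(N)]
\item if a smooth $\chi$ touches $\psi_*$ from below at $p\in\W$, locally in $\overline H$, then $\partial_t\chi(p)\le0$; if it touches $\psi^*$ from above, then $\partial_t\chi(p)\ge0$.
\end{enumerate}
Then $\psi_*=\psi^*=:\psi$ on $\overline H$. Moreover there is $\xi\in V_1$, with $\xi\perp\nu$ and $|\xi|\le C$, such that
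\[
|\psi(x)-\psi(e)-\langle\xi,\pi x\rangle|\le C\|x\|^{1+\gamma}\quad\text{on }\overline H\cap\B_3 .
\]
\end{proposition}

\subsection{Removing the long jumps}
Use a smooth symmetric cutoff to write $K=K_0+K_\infty$. Here both parts are nonnegative, $K_0$ is supported in $\B_1$, and $K_\infty$ vanishes near $e$. Put $c_0=\int K_\infty$ and
\[
\A f(x)=\mathrm{p.v.}\!\int(f(x)-f(xg))K_0(g)\,dg+c_0f(x)=Lf(x)+\int f(xg)K_\infty(g)\,dg .
\]
The first formula makes sense for functions of any growth, and the touching principle holds for $\A$ as well.

Let $k_0(\tau)$ and $k_\infty(\tau)$ be the integrals of $K_0(h,\tau)$ and $K_\infty(h,\tau)$ over $h\in\W$. Then $k_\infty$ is comparable to $(1+|\tau|)^{-1-2s}$. If $h_i$ is a first-layer coordinate of $h$, then \eqref{eq:marginal} gives $\int h_iK(h,\tau)\,dh=0$ for $\tau\ne0$. Hence
\begin{equation}\label{eq:moment}
\int_\W h_iK_0(h,\tau)\,dh=-\int_\W h_iK_\infty(h,\tau)\,dh\quad\text{is bounded, and vanishes for }|\tau|\ge1 .
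\end{equation}
The shell where $\|g\|$ is of order $r$ contributes at most $Cr^{1-s}$ to the next integral. So for $t>0$ and $g=(h,\tau)$,
\begin{equation}\label{eq:second}
\int\|g\|^2(t+\tau)_+^{s-1}K_0(g)\,dg\le C(1+t)^{s-1}.
\end{equation}

Below, $\mathcal D$ denotes any product of right-invariant vector fields of $\W$, acting on $w$. These fields generate the left translations $(w,t)\mapsto(aw,t)$, so they commute with $\A$. A function $f$ on $H$ or on $\W$ is \emph{tame} if every $\mathcal Df$ is continuous and bounded by a polynomial. In each statement, the polynomials in the conclusion depend only on those in the hypothesis.

\begin{lemma}\label{lem:normal}
Let $\psi$ be tame on $H$, and let $\A(t_+^{s-1}\psi)$ be polynomially bounded on $H$. Then there are functions $a,b$ on $\W$ and a polynomial $P$ such that $|a|+|b|\le P$ and
\[
|\psi(w,t)-a(w)-b(w)t|\le P(w)t^{1+\gamma}\quad\text{for }0<t\le\tfrac12 .
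\]
\end{lemma}
\begin{proof}
Let $f=t_+^{s-1}\psi$ and $0<t<1$. Split $f(x)-f(xg)$ as
\[
\big[f(w,t)-f(w,t+\tau)\big]-\big[f(wc_t(h),t+\tau)-f(w,t+\tau)\big].
\]
We integrate against $K_0$ over $|\tau|>\eta$ and let $\eta\to0$ in the sense of distributions.

Expand the second bracket in $h$. It is a linear form in the $h_i$ with coefficients $O((t+\tau)_+^{s-1})$, plus a remainder $O(\|g\|^2(t+\tau)_+^{s-1})$. The implied constants grow polynomially in $w$. By \eqref{eq:moment} and \eqref{eq:second}, its contribution is polynomially bounded, uniformly in $\eta$.

The first bracket together with $c_0f$ contributes $(-\partial_t^2)^s\tilde f+k_\infty*\tilde f$, where $\tilde f=f\one_{\{t<3\}}$ and the convolution is in $t$. So $(-\partial_t^2)^s\tilde f(w,\cdot)$ is bounded on $(0,1)$ by a polynomial in $w$. By continuity in $w$ this holds for every $w$. Now apply (O3).
\end{proof}

\begin{lemma}\label{lem:product}
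On $H$, the function $\A(t_+^{s-1})$ is comparable to $(1+t)^{s-1}$. For smooth $\chi$,
\[
\big|\A(t_+^{s-1}\chi)-\chi\,\A(t_+^{s-1})\big|(x)\le C(1+t)^{s-1}\sup_{\B(x,1)}\big(|\nh\chi|+|\nh^2\chi|\big).
\]
\end{lemma}
\begin{proof}
By (O1), $\A(t_+^a)=k_\infty*t_+^a$ on $H$ for $a=s-1$ and $a=s$. This gives the first claim. The difference in the second claim is
\[
-\mathrm{p.v.}\!\int(t+\tau)_+^{s-1}(\chi(xg)-\chi(x))K_0(g)\,dg .
\]
Expand $\chi$ by \eqref{eq:taylor}. The terms in $h_i$ and the remainder are controlled by \eqref{eq:moment} and \eqref{eq:second}. The term in $\tau$ involves
\[
\mathrm{p.v.}\!\int\tau(t+\tau)_+^{s-1}k_0(\tau)\,d\tau=t\,\A(t_+^{s-1})-\A(t_+^s).
\]
The right side is bounded for $t\le2$, and the left side is $O(t^{s-1})$ for $t\ge2$.
\end{proof}

\subsection{A barrier and the Dirichlet problem}
Let $N(x)=\sum_jx_j^{2k!/d_j}$, where the $x_j$ are graded coordinates of $(w,t)$ and $d_j$ are their degrees. For an integer $n\ge1$ put
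\[
\beta(x)=\big(1+N(\delta_\eta x)\big)^n\big(2-\tanh(\eta t)\big).
\]
This function grows at least like $\|x\|^{2n}$. Its horizontal derivatives of order one and two are at most $C_n\eta\beta$. By Lemma~\ref{lem:product} we can fix $\eta=\eta(n)$ so small that
\begin{equation}\label{eq:beta}
\A(t_+^{s-1}\beta)>0\ \text{ in }H,\qquad \beta(w,t)\le(1-\eta t/4)\,\beta(w,0)\ \text{ for }0\le t\le1 .
\end{equation}
In particular $\partial_t\beta<0$ on $\W$.

This gives a maximum principle. Let $\psi$ be continuous on $\overline H$ with polynomial growth. If $\A(t_+^{s-1}\psi)\le0$ in $H$ and $\psi\le0$ on $\W$, then $\psi\le0$. Otherwise, for large $n$, the quotient $\psi/\beta$ has a positive maximum in $H$, and the touching principle contradicts \eqref{eq:beta}.

Let $X$ be the symmetric L\'evy process on $\G$ with jump kernel $K_0$, and let $\tau_H$ be its exit time from $H$. For tame $f$ put
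\[
\mathcal Rf(x)=\mathbb E_x\int_0^{\tau_H}e^{-c_0r}f(X_r)\,dr .
\]
The jumps are bounded, so the moments of $\|X_r\|$ grow polynomially in $r$. Hence $\mathcal Rf$ is polynomially bounded, and it vanishes off $H$. Dynkin's formula and the symmetry of $\mathcal R$ give $\A\mathcal Rf=f$ in $H$. Thus $\mathcal Rf$ is continuous in $H$, by \eqref{eq:interior} applied to its truncations. Also $\mathcal D\mathcal R=\mathcal R\mathcal D$, so $\mathcal Rf$ is tame. In Lemma~\ref{lem:normal} for $t^{1-s}\mathcal Rf$ we must have $a=0$, because $\mathcal Rf$ is locally bounded. Therefore
\begin{equation}\label{eq:Rsmall}
|t^{1-s}\mathcal D\mathcal Rf(w,t)|\le t\,P_{\mathcal D}(w)\quad\text{for }t\le\tfrac12,
\end{equation}
with polynomials $P_{\mathcal D}$.

For tame $a$ on $\W$, the function $\A(t_+^{s-1}a)$ is tame on $H$ by Lemma~\ref{lem:product}. Put
\[
\mathcal Pa=a-t^{1-s}\mathcal R\big[\A(t_+^{s-1}a)\big].
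\]
Then $\mathcal Pa$ is tame, it extends continuously to $\overline H$ with trace $a$, and $\A(t_+^{s-1}\mathcal Pa)=0$ in $H$. The operator $\mathcal P$ commutes with $\mathcal D$. By the maximum principle,
\begin{equation}\label{eq:P}
|\mathcal Pa|\le\|a\|_\beta\,\beta,\qquad\text{where }\|a\|_\beta=\sup_\W|a|/\beta(\cdot,0).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Let $f=t_+^{s-1}\psi$. Since $\int_{\B_R}|f|\le CR^{Q+s+\gamma}$ for $R\ge1$, we have $\|f\|_*\le C$. In $H$,
\[
\A f=F,\qquad F(x)=\int f(y)K_\infty(x^{-1}y)\,dy .
\]
The kernel $K_\infty$ is smooth, so $F$ is tame with universal bounds. We construct a regular solution with the same right side, and then compare.

Let $\psi_0=t^{1-s}\mathcal RF$ and $0<\sigma\le\frac12$. By \eqref{eq:beta} and \eqref{eq:P}, the map $a\mapsto\mathcal Pa(\cdot,\sigma)$ has norm at most $1-\eta\sigma/4$ for $\|\cdot\|_\beta$, for every $n$. By \eqref{eq:Rsmall}, $\|\mathcal D\psi_0(\cdot,\sigma)\|_\beta\le C_{\mathcal D}\sigma$ if $n$ is large enough in terms of $\mathcal D$. So the Neumann series gives a solution of
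\[
a_\sigma=(\mathcal Pa_\sigma+\psi_0)(\cdot,\sigma),
\]
which is tame with bounds independent of $\sigma$.

Apply Lemma~\ref{lem:normal} to $\mathcal Pa_\sigma+\psi_0$. This function takes the value $a_\sigma$ both at $t=0$ and at $t=\sigma$, so its coefficient $b$ satisfies $|b|\le\sigma^\gamma P$. Along a sequence $\sigma\to0$, the functions $a_\sigma$ converge to a tame function $a$, also in $\|\cdot\|_\beta$ for large $n$. By \eqref{eq:P}, the function $\Psi=\mathcal Pa+\psi_0$ satisfies
\begin{equation}\label{eq:Psi}
\A(t_+^{s-1}\Psi)=F\ \text{ in }H,\qquad |\Psi(w,t)-a(w)|\le P(w)t^{1+\gamma}\ \text{ for }t\le\tfrac12 .
\end{equation}

Suppose that $\psi^*>\Psi$ somewhere. For large $n$, the function $(\psi^*-\Psi)/\beta$ attains a maximum $m>0$ at some $p\in\overline H$. If $p\in H$, then $mt_+^{s-1}\beta$ touches from above the function $f-t_+^{s-1}\Psi$, which $\A$ annihilates in $H$. This contradicts \eqref{eq:beta}. If $p\in\W$, then by \eqref{eq:Psi} the function $a+m\beta+\kappa t$ touches $\psi^*$ from above at $p$, for every $\kappa>0$. For small $\kappa$ its $t$-derivative at $p$ is negative, which contradicts (N).

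So $\psi^*\le\Psi$, and in the same way $\psi_*\ge\Psi$. The estimate follows from \eqref{eq:Psi} and Taylor's formula for $a$.
\end{proof}

\section{Proof of Theorem~\ref{thm:flat}}\label{s:flat}

\begin{lemma}\label{lem:test}
Let $\chi\in C_c^\infty(\G)$, $m\in\mathbb R$, $\Phi=x_\nu+\eps(\chi+m)$ and $a\in\{s,s+\gamma\}$. For small $\eps$, at every point where $\Phi>0$,
\[
\big|L(\Phi_+^a)+c_a|\nh\Phi|^{2s}\Phi^{a-2s}\big|\le C_\chi\eps .
\]
\end{lemma}
\begin{proof}
Write $\Phi(xg)=\Phi(x)+\langle\nh\Phi(x),\pi g\rangle+E(g)$. Then $|E|\le\eps_r:=C_\chi\eps\min\{r^2,r\}$ on $\B_r$. If $E$ is dropped, (O1) gives exactly $-c_a|\nh\Phi|^{2s}\Phi^{a-2s}$.

Integrate first along the direction of $\nh\Phi(x)$. Since $a\le1$, dropping $E$ changes $\Phi(xg)_+^a$ by at most $Cr^{Q-1+a}\eps_r$ in $L^1(\B_r)$. So the total error is at most $C\sum r^{a-1-2s}\eps_r$, summed over dyadic $r$. This is $O(\eps)$ because $2s-1<a<2s$.
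\end{proof}

We say that $u$ is \emph{$(\eps,\nu)$-flat} if it is an $\eps^2$-minimizer in $\B_{1/\eps}$, $e\in\F(u)$, and
\begin{equation}\label{eq:flat}
(x_\nu-\eps\omega)_+^s\le u\le(x_\nu+\eps\omega)_+^s\quad\text{a.e. on }\G .
\end{equation}

\begin{proposition}\label{prop:improve}
There are $\theta,\eps_1\in(0,1)$ and $C$ such that, if $u$ is $(\eps,\nu)$-flat with $\eps\le\eps_1$, then $u_{e,\theta}$ is $(\theta^{\gamma/2}\eps,\nu')$-flat for some unit vector $\nu'$ with $|\nu'-\nu|\le C\eps$.
\end{proposition}
\begin{proof}
The constants $\theta$ and $C$ are fixed in Step 3, independently of the sequence below. Suppose the claim fails for $(\eps_j,\nu_j)$-flat functions $u_j$, with $\eps_j\to0$ and $\nu_j\to\nu$. Let $H=\{x_\nu>0\}$ and $t=x_\nu$. Let $P_j$ be the closure of $\{u_j>0\}$ in $\B_{1/\eps_j}$, and put
\[
\psi_j=\frac{u_j^{1/s}-x_{\nu_j}}{\eps_j}\ \text{ on }P_j,\qquad f_j=\frac{u_j-U_{\nu_j}}{s\eps_j}\ \text{ on }\G .
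\]

\emph{Step 1: the interior equation.} By \eqref{eq:flat}, $|\psi_j|\le\omega$. Integrating \eqref{eq:flat} along $\nu_j$ gives, for $R\ge1$ and $\eta>0$,
\[
\int_{\B_R\cap\{|x_{\nu_j}|<\eta\}}|f_j|\le CR^{Q+\gamma}\big(\eta+\eps_jR^{1+\gamma}\big)^s .
\]
Since $\gamma(1+s)<s$, the $f_j$ are bounded in $\|\cdot\|_*$. The same estimate shows that no mass concentrates on $\W$ or escapes to infinity. On compact subsets of $H$ we have $Lf_j=O(\eps_j)$, by \eqref{eq:EL}. By \eqref{eq:interior}, a subsequence converges locally uniformly in $H$ and in $\|\cdot\|_*$. The limit $f$ vanishes off $H$ and satisfies $Lf=0$ in $H$. Consequently $\psi_j\to\psi=t^{1-s}f$ locally uniformly in $H$.

For $x\in\overline H$, let $\psi_*(x)$ and $\psi^*(x)$ be the smallest and the largest subsequential limits of $\psi_j(x_j)$, over all $x_j\in P_j$ with $x_j\to x$.

\emph{Step 2: the condition} (N). Suppose $\chi$ touches $\psi_*$ from below at $p\in\W$, with $\partial_t\chi(p)=2\kappa>0$. Choose $\chi_1\in C_c^\infty(\G)$ equal to $\chi-\kappa t-|x-p|^2$ near $p$, where $|\cdot|$ is the Euclidean norm. Let $D$ be a small closed cylinder about $p$ in the coordinates $(w,t)$, on which $t_+^{1+\gamma}/s\le\kappa t_+$. Put
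\[
\Phi=x_{\nu_j}+\eps_j(\chi_1+m),\qquad v=\Phi_+^s+\eps_j\Phi_+^{s+\gamma}.
\]
Let $m=m_j$ be the largest number for which $v\le u_j$ on $D$. By \eqref{eq:flat}, $m_j$ is bounded. Pass to a subsequence along which $\psi_j(y_j)\to\psi_*(p)$ for some $y_j\to p$. Since $u_j^{1/s}\ge\Phi$ at $y_j$, we get $\limsup m_j\le0$.

By maximality there is $x_j\in D$ with $\Phi(x_j)\ge0$ and $u_j(x_j)=v(x_j)$. This point lies in $P_j$, because $\Phi$ increases in $t$. Moreover
\[
\psi_j(x_j)=\chi_1(x_j)+m_j+\Phi(x_j)^{1+\gamma}/s+o(1).
\]
Any limit point $x$ of $(x_j)$ thus satisfies $\chi(x)\le\psi_*(x)\le\chi(x)-|x-p|^2$. So $x_j\to p$ and $\Phi(x_j)\to0$.

If $\Phi(x_j)=0$, then $x_j\in\F(u_j)$, and Lemma~\ref{lem:FBC} gives $|\nh\Phi(x_j)|\le1$. But
\[
|\nh\Phi(x_j)|^2=1+2\kappa\eps_j+o(\eps_j).
\]
If $\Phi(x_j)>0$, apply the touching principle to the function equal to $v$ on $D$ and to $u_j$ elsewhere. We have $\|u_j-v\|_*\le C\eps_j$, so \eqref{eq:EL} and Lemma~\ref{lem:test} give
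\[
-\eps_j^2\le C\eps_j-c\,\eps_j\,\Phi(x_j)^{\gamma-s},
\]
with $C$ and $c>0$ independent of $j$. Since $\gamma<s$, both cases are impossible for large $j$.

Now suppose $\chi$ touches $\psi^*$ from above, with $\partial_t\chi(p)=-2\kappa<0$. Take $\chi_1=\chi+\kappa t+|x-p|^2$ and $v=\Phi_+^s-\eps_j\Phi_+^{s+\gamma}$. Let $m_j$ be the smallest $m$ for which $\Phi\ge0$ and $u_j\le v$ on $P_j\cap D$. The argument above then applies with all inequalities reversed.

\emph{Step 3: the new direction.} Proposition~\ref{prop:linear} now applies. Thus $\psi_*=\psi^*$ is continuous, and it vanishes at $e$ because $\psi_j(e)=0$. Let $\nu_j'$ be the unit vector in the direction of $\nu_j+\eps_j\xi$. Since $\xi\perp\nu$, we have $\nu_j'=\nu_j+\eps_j\xi+o(\eps_j)$. Hence, uniformly on $P_j\cap\B_2$,
\[
|u_j^{1/s}-x_{\nu_j'}|\le\eps_j\big(C\|x\|^{1+\gamma}+o(1)\big).
\]
On $\B_1\setminus P_j$ we have the one-sided bound $x_{\nu_j'}\le\eps_j(C\|x\|^{1+\gamma}+o(1))$. Indeed, if $x_{\nu_j'}>0$ at such a point, moving a distance $O(\eps_j)$ along $\nu_j$ leads to a point of $\F(u_j)$, and this motion increases $x_{\nu_j'}$. Off $\B_1$ we use \eqref{eq:flat} and $|x_{\nu_j'}-x_{\nu_j}|\le C\eps_j\|x\|$.

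So there is a universal $C_1$ such that, for every fixed $\theta\in(0,1)$ and large $j$,
\[
\big(x_{\nu_j'}-C_1\eps_j(\theta+\|x\|)^{1+\gamma}\big)_+^s\le u_j\le\big(x_{\nu_j'}+C_1\eps_j(\theta+\|x\|)^{1+\gamma}\big)_+^s\quad\text{on }\G .
\]
Fix $\theta$ with $C_1\theta^{\gamma/2}\le1$. Then $(u_j)_{e,\theta}$ satisfies \eqref{eq:flat} with $\theta^{\gamma/2}\eps_j$ and $\nu_j'$. It is a $\theta^\gamma\eps_j^2$-minimizer in the required ball, because $\gamma\le s$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Replace $u$ by $U_\nu$ outside $\B_1$. Since $\|u\|_*\le C$, the new function is a $C$-minimizer in $\B_{1/2}$, and it satisfies \eqref{eq:flat0} on $\G$. Fix a small $\eps\le\eps_1$. Choose $r$ small in terms of $\eps$, and then $\eps_0\le\eps r/2$. For every $p\in\F(u)\cap\B_{1/4}$ we have $|p_\nu|\le\eps_0$, so $u_{p,r}$ is $(\eps,\nu)$-flat.

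Iterate Proposition~\ref{prop:improve}. The directions converge geometrically to a vector $\nu(p)$ with $|\nu(p)-\nu|\le C\eps\le1/20$, and we obtain \eqref{eq:expansion} for small $r_0$. Comparing the expansions at $p$ and $q$ on $\B(p,d(p,q))$ gives the first estimate in \eqref{eq:cone}. Also
\[
|(p^{-1}q)_{\nu(p)}|\le Cd(p,q)^{1+\gamma/2},
\]
which gives the second estimate if $r_0$ is small.

By Whitney's extension theorem in Carnot groups \cite{FSSC}, there is a function $\Phi$ with continuous horizontal gradient such that $\Phi=0$ and $\nh\Phi=\nu(\cdot)$ on $\F(u)$ near $p$. Near $p$, $\Phi$ is strictly increasing along the flow lines of $\nu$. By \eqref{eq:expansion}, each of these lines passes from $\{u=0\}$ to $\{u>0\}$. So it meets $\F(u)$, and it does so at the only zero of $\Phi$ on the line. Hence $\{u>0\}=\{\Phi>0\}$ near $p$.
\end{proof}

\section{Proof of Theorem~\ref{thm:sing}}\label{s:sing}

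\subsection{Counting balls}
Let $n(A,\ell)$ be the largest number of points of $A$ with mutual distances at least $\ell$. Let $\Sigma_\ell(u)$ be the set of $p\in\F(u)$ such that $u$ is not flat at $(p,r)$ for any $r\ge\ell$. These sets increase with $\ell$ and contain the singular set. Put
\[
S(u,\ell)=n(\Sigma_\ell(u)\cap\overline\B_1,\ell).
\]
In the setting of Lemma~\ref{lem:compact}, suppose $u$ is flat at $(p,r)$ and $\F(u_j)\ni p_j\to p$. Then $u_j$ is flat at $(p_j,r)$ for large $j$, by uniform convergence and the statement on zero sets. Hence
\begin{equation}\label{eq:usc}
\limsup_jS(u_j,\ell)\le S(u,\ell).
\end{equation}

\begin{lemma}\label{lem:cover}
Let $d\neq Q-1$. If $S(u,r)\le C_0r^{-d}$ for all $r\le1$, then for $\ell\le1$,
\[
n(\F(u)\cap\overline\B_1,\ell)\le C(C_0,d)\,\ell^{-\max\{d,Q-1\}}.
\]
\end{lemma}
\begin{proof}
We first claim that, if $p\in\F(u)\setminus\Sigma_r(u)$ and $\ell\le r$, then
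\[
n(\F(u)\cap\B(p,r_0r),\ell)\le C(r/\ell)^{Q-1}.
\]
Translate $p$ to $e$, and use the coordinates $(w,t)$ of the direction of flatness. Let $q,q'$ be points of this set with $d(q,q')\ge\ell$. If $\B(q,\ell/5)$ and $\B(q',\ell/5)$ contained points with the same $w$, then $|(q^{-1}q')_\nu|\ge d(q,q')-4\ell/5$, contrary to \eqref{eq:cone}. So these balls have disjoint projections to $\W$. Each projection has measure at least $c\ell^{Q-1}$, and all of them lie in a set of measure $Cr^{Q-1}$. This proves the claim.

For dyadic $r\in[\ell,1)$, cover $(\Sigma_{2r}\setminus\Sigma_r)\cap\overline\B_1$ by $Cr^{-d}$ balls of radius $r_0r$ centered in this set. Cover $\F(u)\cap\overline\B_1\setminus\Sigma_1$ by boundedly many such balls with $r=1$. The rest lies in $\Sigma_{2\ell}$. The total count is at most $C\sum_rr^{-d}(r/\ell)^{Q-1}$.
\end{proof}

By a \emph{class} we mean a set of entire minimizers with $e\in\F(u)$ that is closed under locally uniform limits and under the maps $u\mapsto u_{p,r}$, $p\in\F(u)$. Classes are compact by Lemma~\ref{lem:compact}. Let $d(\C)$ be the infimum of the $d\ge0$ for which
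\[
\sup\{\ell^dS(u,\ell):u\in\C,\ \ell\le1\}<\infty .
\]
We say that a continuous function $\Theta\ge0$ on $\C$ has \emph{exponent $a$} if, for each $\eta>0$,
\[
n\big(\{p\in\F(u)\cap\overline\B_1:\Theta(u_{p,\ell})>\eta\},\ell\big)\le C_{\Theta,\eta}\,\ell^{-a}\quad\text{for all }u\in\C,\ \ell\le1 .
\]

\begin{lemma}\label{lem:reduce}
Let $\C'\subset\C$ be classes. Suppose that countably many functions $\Theta_i$ on $\C$ have exponent $a$, and that all their common zeros lie in $\C'$. Then $d(\C)\le\max\{a,d(\C')\}$.
\end{lemma}
\begin{proof}
Let $d>\max\{a,d(\C')\}$, and fix $\theta<1$ with $S(\cdot,\theta)\le\theta^{-d}$ on $\C'$. By compactness and \eqref{eq:usc} there are $I$ and $\eta$ such that the same bound holds for every $u\in\C$ with $\Theta_i(u)\le\eta$ for all $i\le I$.

Let $u\in\C$ and $S_j=S(u,\theta^j)$. The set $\Sigma_{\theta^{j+1}}(u)\cap\overline\B_1$ is covered by $S_j$ balls $\B(p,\theta^j)$ whose centers are $\theta^j$-separated points of $\F(u)\cap\overline\B_1$. All but $C\theta^{-ja}$ of the centers satisfy $\Theta_i(u_{p,\theta^j})\le\eta$ for $i\le I$. Each of those balls contributes at most $\theta^{-d}$ to $S_{j+1}$, and each of the others at most $C\theta^{-Q}$. Thus $S_{j+1}\le\theta^{-d}S_j+C\theta^{-ja}$, which gives $S_j\le C\theta^{-jd}$.
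\end{proof}

\subsection{Comparison with a translate}

\begin{lemma}\label{lem:exchange}
Let $u,v$ be entire minimizers, $z=(v-u)_+$ and $z'=(u-v)_+$. Let $\vartheta:\G\to[0,\pi/2]$ be Lipschitz with compact support, and put $\zeta=\sin^2\vartheta$. Then
\[
2\iint\zeta_xz_xz'_y\,K\le\iint z_xz_y\,|\vartheta_x-\vartheta_y|^2K+\Lambda\,\big|\{0<\zeta<1\}\cap\{u=0<v\}\big| ,
\]
where $K$ stands for $K(x^{-1}y)\,dx\,dy$.
\end{lemma}
\begin{proof}
Test $u$ with $\zeta z$ and $v$ with $-\zeta z$, and add. The two measure terms add up to the last term in the statement, which we call $T$. We get $2\E(v-u,\zeta z)-2\E(\zeta z)\le T$. Since $v-u=z-z'$ and $zz'=0$, this reads
\[
2\iint\zeta_xz_xz'_y\,K\le-2\E(\xi z,\zeta z)+T,\qquad\xi=1-\zeta .
\]
By the inequality of arithmetic and geometric means,
\begin{align*}
-(\xi_xz_x-\xi_yz_y)(\zeta_xz_x-\zeta_yz_y)&\le z_xz_y\big(\sqrt{\xi_x\zeta_y}-\sqrt{\xi_y\zeta_x}\big)^2\\
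&=z_xz_y\sin^2(\vartheta_x-\vartheta_y).\qedhere
\end{align*}
\end{proof}

Let $\C_0$ be the class of all entire minimizers with $e\in\F(u)$. We call $D\in[Q-1,Q]$ \emph{admissible} if $n(\F(u)\cap\overline\B_1,\ell)\le C\ell^{-D}$ for all $u\in\C_0$ and $\ell\le1$. Clearly $Q$ is admissible.

\begin{proposition}\label{prop:translate}
Let $D$ be admissible. Put $q=s/2$, or let $q\in(0,1)$ be arbitrary if $D=Q-1$. Let $u\in\C_0$, $\ell\le1$ and $\|g\|\le N\ell$. Suppose that $v(x)=u(xg)$ is also an entire minimizer. Then
\[
\int_{\B_2}\int_\G(v-u)_+(x)\,(u-v)_+(y)\,K(x^{-1}y)\,dy\,dx\le C_{N,D,q}\,\ell^{\,Q-D+q}.
\]
\end{proposition}
\begin{proof}
Put $b=Q-D\in[0,1]$ and $\rho=\min\{1,\ell+\dist(\cdot,\F(u))\}$. Admissibility and scaling give
\begin{equation}\label{eq:tube}
|\{\rho\le r\}\cap\B(x,R)|\le Cr^bR^{Q-b}\quad\text{for }r\le R,\ r<1 .
\end{equation}
By \eqref{eq:entire}, the function $z=(v-u)_+$ satisfies $z\le C\ell\rho^{s-1}$.

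For $R\in[3,4]$ let $\vartheta^R$ be the function $\frac\pi2(R-\|x\|)/\rho(x)$, truncated to $[0,\pi/2]$. It equals $\pi/2$ on $\B_2$ and vanishes off $\B_4$. Since $\rho$ is $1$-Lipschitz, with $d=d(x,y)$ we have
\[
|\vartheta^R_x-\vartheta^R_y|\le Cd/\rho(x),\qquad\int_3^4|\vartheta^R_x-\vartheta^R_y|\,dR\le Cd .
\]
Apply Lemma~\ref{lem:exchange} and average over $R$. A point $x$ lies in the transition region for a set of $R$ of length at most $\rho(x)$. The set $\{u=0<v\}$ lies within distance $N\ell$ of $\F(u)$. So by \eqref{eq:tube} the measure term averages to at most $C\ell^{1+b}$. The other term averages to at most $C\int_{\B_4}zI$, where
\[
I(x)=\int z(y)\min\{1,\,d,\,d^2/\rho(x)\}\,K(x^{-1}y)\,dy .
\]

Put $\sigma=0$ in the general case, and $\sigma=1-s$ if $D=Q-1$. Then $z\le C\ell^{s+\sigma}\rho^{-\sigma}$. By \eqref{eq:tube}, the average of $\rho^{-\sigma}$ over $\B(x,R)$ is at most $C\min\{R,1\}^{-\sigma}$. Split the integral into the regions $d\le\rho(x)/2$, $\rho(x)/2<d\le1$ and $d>1$. Summing over dyadic $R$, and using $q<\min\{1,2s+\sigma\}$, we get
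\[
I(x)\le C\ell^{s+\sigma}\Big(1+\sum_{\rho(x)/2\le R\le1}R^{1-2s-\sigma}\Big)\le C\ell^{s+\sigma}\rho(x)^{q-2s-\sigma}.
\]
In both cases $1+s+\sigma-q>b$. So \eqref{eq:tube} and $\rho\ge\ell$ give
\[
\int_{\B_4}zI\le C\ell^{1+s+\sigma}\int_{\B_4}\rho^{\,q-1-s-\sigma}\le C\ell^{\,b+q}.\qedhere
\]
\end{proof}

\subsection{Descending the central series}

\begin{proposition}\label{prop:dim}
$d(\C_0)\le Q-2$.
\end{proposition}
\begin{proof}
Let $D$ and $q$ be as in Proposition~\ref{prop:translate}. We first show that
\begin{equation}\label{eq:boot}
d(\C_0)\le\max\{D-q,\,Q-2\}.
\end{equation}
Choose a basis $Z_1,\dots,Z_J$ of $[\mathfrak g,\mathfrak g]$ consisting of homogeneous vectors, ordered by decreasing degree. Then $I_j=\operatorname{span}(Z_1,\dots,Z_j)$ is an ideal and $[\mathfrak g,Z_j]\subset I_{j-1}$. Let $\C_j\subset\C_0$ consist of the functions invariant under the normal subgroup $\exp I_j$.

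Let $u\in\C_{j-1}$ and $Z=Z_j$, or let $u\in\C_J$ and $Z\in V_1$. Write $i$ for the degree of $Z$, and $f^\tau(x)=f(x\exp(\tau Z))$. In both cases $u^\tau(x)=u(\exp(\tau Z)x)$. So $u^\tau$ is a left translate of $u$, and hence an entire minimizer. Also $(u_{p,\ell})^\tau=(u^{\tau\ell^i})_{p,\ell}$.

\emph{Step 1: monotonicity.} For rational $\tau$ and integer $R\ge1$ put
\[
\Theta(u)=\int_{\B_R}(u^\tau-u)_+\cdot\int_{\B_R}(u-u^\tau)_+ .
\]
Apply Proposition~\ref{prop:translate} to $v=u^{\tau\ell^i}$. If $\Theta(u_{p,\ell})>\eta$, then $\B(p,R\ell)\times\B(p,R\ell)$ contributes at least $c\eta\ell^Q$ to its left side. For $\ell$-separated centers these sets have bounded overlap. So $\Theta$ has exponent $D-q$.

If all these functions vanish at $u$, then $u^\tau-u$ has a constant sign for each rational $\tau$. One sign occurs for infinitely many $\tau=1/m!$. Hence $u^\tau$ is monotone in $\tau$. For $Z=Z_j$, let $\C_j'\subset\C_{j-1}$ be the class of such $u$. Lemma~\ref{lem:reduce} gives
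\[
d(\C_{j-1})\le\max\{D-q,d(\C_j')\}.
\]

\emph{Step 2: invariance.} Let $Z=Z_j$, so that $i\ge2$. Suppose $f$ is bounded and $f^\tau-f$ has a constant sign. Moving the translation onto a smooth cutoff gives
\begin{equation}\label{eq:monotone}
\int_{\B_2}|f^\tau-f|\le C|\tau|\,\|f\|_\infty\quad\text{for }|\tau|\le1 .
\end{equation}
On $\C_j'$ consider $\Theta(u)=|\B_R\cap(\{u^1>0\}\,\triangle\,\{u>0\})|$, which is continuous by Lemma~\ref{lem:compact}. Use \eqref{eq:monotone} with $f=\one_{\{u>0\}}$ and $\tau=\ell^i\le\ell^2$. Each center with $\Theta(u_{p,\ell})>\eta$ contributes $\eta\ell^Q$, so $\Theta$ has exponent $Q-2$. By Corollary~\ref{cor:cork} and monotonicity, the common zeros form the class $\C_j''$ of those $u\in\C_j'$ whose positivity set is invariant under $\exp(\mathbb RZ)$.

On $\C_j''$ consider $\Theta(u)=\int_{\B_R}|u^1-u|$. The function $\mathsf d=\dist(\cdot,\{u=0\})$ is now invariant too, since left translations are isometries. So \eqref{eq:monotone} applies to $f=u/\mathsf d^s$, extended by zero, which is bounded by \eqref{eq:entire}. Each center with $\Theta(u_{p,\ell})>\eta$ contributes $c\eta\ell^Q$, so this $\Theta$ also has exponent $Q-2$. Its common zeros lie in $\C_j$. Two applications of Lemma~\ref{lem:reduce} give
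\[
d(\C_j')\le\max\{Q-2,d(\C_j)\}.
\]

\emph{Step 3: the abelian quotient.} Elements of $\C_J$ are functions on $V_1$. Use the functions $\Theta$ of Step 1 for all $Z$ in a countable dense subset of $V_1$. At a common zero $u$, the closed convex cone
\[
T=\{Z\in V_1:u^\tau\ge u\text{ for all }\tau>0\}
\]
satisfies $T\cup(-T)=V_1$. So $T$ contains a half-space, and $u$ is a nondecreasing function of $x_\nu$ for some $\nu$. Since $e\in\F(u)$, this function is positive exactly on $(0,\infty)$, where it is $s$-harmonic. By (O2), continuity and Lemma~\ref{lem:slope}, $u=U_\nu$. For such functions $\Sigma_\ell$ is empty. Lemma~\ref{lem:reduce} gives $d(\C_J)\le D-q$, and \eqref{eq:boot} follows.

\emph{Step 4: improving $D$.} Let $d_0=d(\C_0)$. By Lemma~\ref{lem:cover}, the number
\[
D=\min\big\{Q,\ \max\{d_0,Q-1\}+s/4\big\}
\]
is admissible. With $q=s/2$, \eqref{eq:boot} gives $d_0\le\max\{d_0,Q-1\}-s/4$, and therefore $d_0<Q-1$. By Lemma~\ref{lem:cover} again, $D=Q-1$ is admissible. Now \eqref{eq:boot} holds for every $q<1$, and so $d_0\le Q-2$.
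\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
The statement is local. After rescaling we may assume that $u$ is an $\eps_0$-minimizer in $\B_4$. Let $Q-2<d<Q-1$. By Proposition~\ref{prop:dim} there is $\theta<1$ with $S(\cdot,\theta)\le\theta^{-d}$ on $\C_0$. By Lemma~\ref{lem:compact} and \eqref{eq:usc}, $S(u_{p,r},\theta)\le\theta^{-d}$ for all $p\in\F(u)\cap\overline\B_1$ and all sufficiently small $r$.

As in Lemma~\ref{lem:reduce}, we get $S(u,\theta^{j+1})\le\theta^{-d}S(u,\theta^j)$ for large $j$. Hence $S(u,\ell)\le C_d\ell^{-d}$. Letting $d\downarrow Q-2$ proves the dimension bound.

Lemma~\ref{lem:cover} now gives $n(\F(u)\cap\overline\B_1,\ell)\le C\ell^{1-Q}$. So the horizontal gradients of the Lipschitz functions $\min\{1,\dist(\cdot,\{u=0\})/\ell\}$ are bounded in $L^1(\B_{1/2})$. These functions converge to $\one_{\{u>0\}}$ as $\ell\to0$. Therefore $\{u>0\}$ has finite horizontal perimeter in $\B_{1/2}$.
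\end{proof}

\section{Proof of Theorem~\ref{thm:FK}}\label{s:FK}

Put $\kappa=2s/Q$. Let $\lambda_*$ be the infimum of $\E(u)$ over all $u\in H^s$ with $u\ge0$, $\|u\|_2=1$ and $|\{u>0\}|\le1$. We call a function attaining it \emph{optimal}. By scaling,
\begin{equation}\label{eq:FK}
\E(v)\,|\{v>0\}|^{\kappa}\ge\lambda_*\|v\|_2^2\quad\text{for }0\le v\in H^s .
\end{equation}
In particular $\lambda_1(\Omega)\ge\lambda_*$ whenever $|\Omega|=1$.

\emph{Step 1: existence.} Let $P_\tau=e^{-\tau\Delta_{\mathcal H}}$. The spectral theorem gives $\|u-P_\tau u\|_2^2\le\tau^s\E(u)$. So if $u$ is a competitor and $\tau^s\E(u)\le1/4$, then $\sup P_\tau u\ge1/2$. Since $\sup P_\tau u\le C\tau^{-Q/4}$, we get $\lambda_*>0$.

We can also translate a minimizing sequence $u_j$ so that $P_\tau u_j(e)\ge1/4$ for a fixed $\tau$. A subsequence then converges weakly in $H^s$, and almost everywhere, to some $u\ne0$. Put $a=\|u\|_2^2\in(0,1]$ and $m=|\{u>0\}|\in(0,1]$.

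For $\eta>0$ let $v_j=(u_j-u-\eta)_+$. The negative part of $u_j-u$ tends to zero in $L^2$ by dominated convergence. Hence
\[
\|v_j\|_2\ge\sqrt{1-a}-\eta-o(1),\quad |\{v_j>0\}|\le1-m+o(1),\quad \E(v_j)\le\lambda_*-\E(u)+o(1).
\]
Apply \eqref{eq:FK} to $u$ and to $v_j$. Let $j\to\infty$ and then $\eta\to0$. If $m<1$, we get
\[
1\ge am^{-\kappa}+(1-a)(1-m)^{-\kappa}>1,
\]
which is absurd. So $m=1$, and then \eqref{eq:FK} for $v_j$ gives $a=1$. Thus $u$ is optimal.

\emph{Step 2: optimal functions are $M$-minimizers.} Let $u$ be optimal. By \eqref{eq:FK}, $|\{u>0\}|=1$. Comparing $u$ with $(u-\eta\varphi)_+$ shows that $\E(u,\varphi)\le\lambda_*\int u\varphi$ for $0\le\varphi\in H^s$. Hence $u\le e^{\lambda_*}e^{-L}u$. The kernel of $e^{-L}$ is in $L^2$, so $u$ is bounded.

Let $\varphi\in H^s$ be supported in a ball of volume $1$. Put $v=(u+\varphi)_+$ and $\mathsf m=|\{v>0\}|-1$, so that $|\mathsf m|\le1$. By \eqref{eq:FK} and convexity,
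\[
\E(u+\varphi)\ge\E(v)\ge\lambda_*(1-\kappa\mathsf m)\|v\|_2^2 .
\]
Since $0\le1-\kappa\mathsf m\le2$ and $\|v\|_2^2-1\ge2\int u(v-u)$, it follows that
\[
\E(u+\varphi)-\E(u)+\kappa\lambda_*\mathsf m\ge\lambda_*(1-\kappa\mathsf m)(\|v\|_2^2-1)\ge-4\lambda_*\|u\|_\infty\|\varphi\|_1 .
\]
So there is $M$ such that $(\Lambda/(\kappa\lambda_*))^{1/2}u$ is an $M$-minimizer in every ball of volume $1$.

\emph{Step 3: conclusion.} By Lemma~\ref{lem:growth}, $u\in C^s(\G)$, so $\Omega=\{u>0\}$ is open. By Lemma~\ref{lem:nondeg}, $|\Omega\cap\B(p,1)|\ge c$ for every $p\in\partial\Omega$. Since $|\Omega|=1$, the boundary $\partial\Omega$ is bounded. Every point of $\Omega$ is within a bounded distance of $\partial\Omega$, so $\Omega$ is bounded too.

The functions $(u-\eta)_+$ have compact support in $\Omega$ and converge to $u$ in $H^s$. Hence $\lambda_1(\Omega)=\lambda_*$, and $u$ is a first eigenfunction of $\Omega$. The density estimate in (1) follows from Corollary~\ref{cor:cork} for small $r$, and then for all $r$ because $\Omega$ is bounded. Theorems~\ref{thm:flat} and~\ref{thm:sing} give the finiteness of the perimeter and claims (2) and (3). The constant in (3) is $(\kappa\lambda_*/\Lambda)^{1/2}$.

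Finally, let $\Omega'$ be any minimizing open set. The operator $P_\tau\one_{\Omega'}$ is Hilbert--Schmidt, so the form domain of $\Omega'$ embeds compactly in $L^2$. Thus $\Omega'$ has a nonnegative normalized first eigenfunction $u$, and $u$ is optimal. Up to a null set, $\{u>0\}$ is contained in $\Omega'$, and both sets have volume one. This completes the proof. \qed

\end{document}
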